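# Puig's finiteness conjecture up to $p$-permutation equivalence, and the Hochschild cohomology of blocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the blocks of finite groups with a given defect group fall into finitely many $p$-permutation equivalence classes. We also prove that $p$-permutation equivalences preserve Hochschild cohomology as a Gerstenhaber algebra, as do isotypies between blocks with abelian defect groups. Hence only finitely many Hochschild cohomology algebras occur for blocks of a given defect, as Donovan's conjecture predicts. The classification of finite simple groups is not used.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$ and let $\mathcal O$ be its ring of Witt vectors. All groups are finite. Let $T^\Delta(G,H)$ be the split Grothendieck group of $p$-permutation $(kG,kH)$-bimodules whose indecomposable summands have twisted diagonal vertices. We write $xy$ for the tensor product over the middle group and $x^\circ$ for the dual.

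For blocks $A=kGa$ and $B=kHb$ put $T^\Delta(A,B)=[A]T^\Delta(G,H)[B]$. A *$p$-permutation equivalence* is an element $\gamma\in T^\Delta(A,B)$ with
$$\gamma\gamma^\circ=[A],\qquad \gamma^\circ\gamma=[B].$$
The notion is the same over $k$ and over $\mathcal O$.

Boltje and Perepelitsky [BP1] asked for necessary and sufficient conditions for such a $\gamma$ to exist, and for the invariants it preserves. They treated group algebras of $p$-groups there. In [BP2] they showed that $p$-permutation equivalence lies between splendid Rickard equivalence and isotypy, and that it preserves defect groups, fusion systems and Külshammer–Puig classes.

Puig's finiteness conjecture predicts finitely many splendid Morita equivalence classes of blocks with a given defect group. Donovan's conjecture predicts the same for Morita equivalence.

### Previous results

* Puig's conjecture holds for cyclic [L1] and Klein four [CEKL] defect groups, and for various restricted families of groups.
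* For arbitrary defect groups, Brauer [Bra] proved finiteness of Cartan matrices up to change of basic set. Bouc and Yılmaz [BY, Theorem 10.6] proved finiteness up to functorial equivalence over an algebraically closed field $\mathbb F$ of characteristic $0$. That relation asks only for an invertible element of $\mathbb F\otimes T^\Delta(A,B)$, and does not even imply a perfect isometry [Y].
* Kessar and Linckelmann [KL] proved that only finitely many *Hilbert series* of Hochschild cohomology occur for blocks of a given defect. Donovan's conjecture would give finitely many algebras.
* A $p$-permutation equivalence gives an isomorphism of centres, by [Bro2], and a graded *linear* isomorphism on Hochschild cohomology, by the transfer maps of [L2].

### New results

**Theorem A.** *For each $d\ge0$, the blocks of finite groups with defect groups of order $p^d$ fall into finitely many $p$-permutation equivalence classes.*

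The bound is effective. The proof also gives a necessary and sufficient condition for equivalence: each block determines a hermitian lattice over a $\mathbb Z$-order depending only on $p$ and $d$, and $p$-permutation equivalences are exactly the isometries of these lattices (Theorem 3.3).

For a commutative $\mathcal O$-algebra $R$, such as $k$ or $\mathcal O$, put $A_R=RGa$. Here $a$ also denotes the lift of the block idempotent to $\mathcal OG$.

**Theorem B.** *Suppose that either*

*(i) $A$ and $B$ are $p$-permutation equivalent, or*

*(ii) $A$ and $B$ have abelian defect groups and are isotypic in the sense of [BP2], recalled in §5.*

*Then $HH^*(A_R)\cong HH^*(B_R)$ as Gerstenhaber algebras over $R$.*

By (ii), this isotypy form of Broué's abelian defect group conjecture already implies the isomorphism of Hochschild cohomology algebras predicted by its derived form. Theorems A and B(i) give at once:

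**Corollary C.** *For fixed $d$ and $R$, only finitely many Gerstenhaber algebras $HH^*(A_R)$ occur, up to isomorphism, for blocks $A$ of defect $d$. In particular, only finitely many graded algebras $HH^*(A)$ and Lie algebras $HH^1(A)$ occur.*

For a power $q$ of $p$, let $A^{(q)}$ be the block of $kG$ obtained by raising all coefficients to the $q$-th power. The blocks $A$ and $A^{(p)}$ need not be Morita equivalent [BK] or $p$-permutation equivalent [Mc]. Kessar [Ke] showed that they are isotypic and that $Z(A)$ is defined over $\mathbb F_p$.

**Theorem D.** *Let $A$ be a block with defect group $D$.*

*(a) Suppose every subgroup of $D$ can be generated by $s$ elements, and put $m=\prod_{i=1}^s(p^i-1)$. If $q\equiv1 \pmod{m^2}$, then $A$ and $A^{(q)}$ are $p$-permutation equivalent.*

*(b) The Gerstenhaber algebra $HH^*(A)$ is defined over $\mathbb F_p$.*

We do not prove the conjectures of Puig or Donovan themselves.

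## 2. Bimodules as operators

We use these facts from [Bro1]. A $p$-permutation $k\Gamma$-module $M$ lifts uniquely to a $p$-permutation $\mathcal O\Gamma$-module. For indecomposable $M$, the Brauer quotient $M(U)$ is nonzero exactly when $U$ lies in a vertex. The map $M\mapsto M(U)$ is a bijection from the indecomposables with vertex $U$ to the projective indecomposable $k[N_\Gamma(U)/U]$-modules.

For a virtual $p$-permutation module $x$, let $\chi_{x,U}$ be the virtual character of $N_\Gamma(U)$ afforded by the lift of $x(U)$. Characters of projective indecomposables are linearly independent. Hence, even when $x$ has complex coefficients,
$$\chi_{x,U}\neq0\quad\text{if $U$ is maximal among the vertices occurring in }x.\tag{1}$$

We identify homomorphisms $\lambda:X\to k^\times$ with their Teichmüller lifts. The next lemma is a form of a known induction theorem of Dress and Boltje.

**Lemma 2.1.** *Let $M$ be an indecomposable $p$-permutation $k\Gamma$-module with vertex $U$. Then $[M]$ is an integral combination of modules $\operatorname{Ind}_X^\Gamma\lambda$, where $\lambda:X\to k^\times$ and $X$ has a normal Sylow $p$-subgroup contained in $U$.*

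*Proof.* By Brauer's induction theorem, the projective $k[N_\Gamma(U)/U]$-module $M(U)$ is an integral combination of modules induced from projective modules of nilpotent subgroups. A projective module of a nilpotent group is induced from its Hall $p'$-subgroup, whose simple modules are monomial. So
$$[M(U)]=\sum_i n_i\,[\operatorname{Ind}_{X_i/U}^{N_\Gamma(U)/U}\lambda_i]$$
with each $X_i/U$ a $p'$-group.

The summands of $\operatorname{Ind}_{X_i}^\Gamma\lambda_i$ have vertices in $U$, and its Brauer quotient at $U$ is the $i$-th module above. Thus $[M]-\sum n_i[\operatorname{Ind}_{X_i}^\Gamma\lambda_i]$ involves only vertices properly contained in $U$. Induct on $|U|$. ∎

Let $Q$ range over representatives of the isomorphism classes of finite $p$-groups. Write $c_g$ for conjugation by $g$. For $u\in\operatorname{Aut}(Q)$ put
$$S_{Q,u}(G)=\{(\alpha,g):\ \alpha:Q\to G\text{ an injective homomorphism},\ g\in G,\ c_g\alpha=\alpha u\}.$$
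The group $G$ acts by ${}^v(\alpha,g)=(c_v\alpha,vgv^{-1})$. Let $V_{Q,u}(G)$ be the space of $G$-invariant functions on $S_{Q,u}(G)$, with inner product $|G|^{-1}\sum\overline FF'$. We take values in $\overline{\mathbb Q}\subset\mathbb C$ and extend scalars when needed.

For $x\in T^\Delta(G,H)$, $(\alpha,g)\in S_{Q,u}(G)$ and $(\beta,h)\in S_{Q,u}(H)$, put
$$\kappa_x(\alpha,g;\beta,h)=\chi_{x,U}(g^{-1},h^{-1}),\qquad U=(\alpha,\beta)(Q)\le G\times H.$$
Define $\Theta_x:V_{Q,u}(H)\to V_{Q,u}(G)$ by
$$(\Theta_xF)(\alpha,g)=\frac1{|H|}\sum_{(\beta,h)}\kappa_x(\alpha,g;\beta,h)\,F(\beta,h).$$

**Lemma 2.2.** *We have $\Theta_{xy}=\Theta_x\Theta_y$, and $\Theta_{x^\circ}$ is the adjoint of $\Theta_x$. If $x\in\mathbb C\otimes T^\Delta(G,H)$ acts as zero for all $(Q,u)$, then $x=0$.*

*Proof.* In our notation, the character formula [BY, Proposition 2.5], which rests on [BP2, Corollary 7.4], reads
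$$\kappa_{xy}(\alpha,g;\epsilon,l)=\frac1{|H|}\sum_{(\beta,h)\in S_{Q,u}(H)}\kappa_x(\alpha,g;\beta,h)\,\kappa_y(\beta,h;\epsilon,l).$$
This gives the first claim. The second holds because Brauer quotients commute with duality. The third follows from (1), since every value of every $\chi_{x,U}$ with $U$ twisted diagonal is a value of $\kappa_x$. ∎

Write $V_Q=V_{Q,1}$. The map $F\mapsto(\sum_gF(\alpha,g)g)_\alpha$ identifies $V_Q(G)$ with the product of the centres of the group algebras of the $C_G(\alpha Q)$, where $\alpha$ is taken up to conjugacy. This makes $V_Q(G)$ a commutative algebra.

For $\chi\in\operatorname{Irr}C_G(\alpha Q)$, let $\phi_{\alpha,\chi}$ be the function supported over the orbit of $\alpha$ with $\phi_{\alpha,\chi}(\alpha,g)=\chi(g^{-1})$. These functions form an orthonormal basis. They are nonzero multiples of the primitive idempotents.

**Lemma 2.3.** *(a) On $V_Q(G)$, the operator $\Theta_{[A]}$ is multiplication by the idempotent whose $\alpha$-component lifts $\operatorname{br}_{\alpha Q}(a)$.*

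*(b) If $\gamma\in T^\Delta(A,B)$ is a $p$-permutation equivalence, then $J=\Theta_\gamma$ satisfies*
$$J(FF')\,J(1)=J(F)\,J(F')\qquad(F,F'\in V_Q(H)).\tag{2}$$

*Proof.* The coefficient of $\phi_{\alpha,\chi}$ in $\Theta_x\phi_{\beta,\psi}$ is the multiplicity of $\chi\times\overline\psi$ in the restriction of $\chi_{x,U}$ to $C_G(\alpha Q)\times C_H(\beta Q)$. In particular it is an integer.

We have $A(U)=0$ unless $\alpha$ and $\beta$ are conjugate, and $A(U)=kC_G(\alpha Q)\operatorname{br}_{\alpha Q}(a)$ when $\alpha=\beta$. This proves (a).

For (b) we use the sum-of-squares argument of [BP1, Lemma 3.1]. The matrix of $J$ is integral, and $J^*J=\Theta_{[B]}$ is diagonal with entries $0$ and $1$. So the nonzero columns of $J$ are, up to sign, distinct standard basis vectors. Thus $J$ kills some primitive idempotents and sends the others to multiples of distinct primitive idempotents. Hence (2) holds for primitive idempotents $F,F'$, and in general by bilinearity. ∎

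## 3. Proof of Theorem A

Fix $d$ and $s$. In this section we consider blocks whose defect groups have order at most $p^d$ and have all their subgroups generated by $s$ elements. Taking $s=d$ covers all blocks of defect $d$.

Put $m=\prod_{i=1}^s(p^i-1)$. Let $\mathcal L$ be a set of representatives of the isomorphism classes of groups of order dividing $p^dm^2$. Define
$$\Lambda=\bigoplus_{L,L'\in\mathcal L}T^\Delta(L,L'),\qquad M_A=\bigoplus_{L\in\mathcal L}[A]\,T^\Delta(G,L).$$
Under matrix multiplication, $\Lambda$ is a ring with anti-involution $\circ$. It is free of finite rank over $\mathbb Z$.

We regard elements of $M_A$ as rows, so $M_A$ is a right $\Lambda$-module. For $x,y\in M_A$ we have
$$x^\circ y=(x_L^\circ y_{L'})_{L,L'}\in\Lambda,\qquad xy^\circ=\sum_Lx_Ly_L^\circ\in T^\Delta(A,A).$$
The first expression is a hermitian form on $M_A$. Passing to such forms is a standard device for categories with duality [QSS]. We show that this form is unimodular, positive definite and of bounded rank. We then apply reduction theory, as Brauer did for Cartan matrices.

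**Lemma 3.1.** *Let $X$ have a normal Sylow $p$-subgroup $P$ of order at most $p^d$, generated by $s$ elements. Then $[kX]$ is a sum of elements $yy^\circ$ with $y\in T^\Delta(X,L)$ and $L\in\mathcal L$.*

*Proof.* We use the Fong–Reynolds reductions. Write $X=P\rtimes E$ and let $N=C_E(P)$, a normal $p'$-subgroup of $X$. Let $e$ be a block idempotent of $kN$, so that $kNe=\operatorname{End}_k(V)$ for a simple module $V$. Let $X_e=P\rtimes E_e$ be the stabiliser of $e$, and put $\bar E=E_e/N$. The $p'$-group $\bar E$ acts faithfully on $P$, hence on its Frattini quotient. So $n=|\bar E|$ divides $m$.

Each $g\in E_e$ acts on $kNe$ as conjugation by a unit $s_g$. The element $gs_g^{-1}$ centralises $kNe$ and acts on $Pe$ as $g$ does. These elements and $Pe$ generate the centraliser of $kNe$ in $kX_ee$, and we get
$$kX_ee\cong\operatorname{End}_k(V)\otimes k_\omega[P\rtimes\bar E]$$
for a cocycle $\omega$ of $\bar E$. Here $ve\mapsto1\otimes v$ for $v\in P$.

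We may choose $\omega$ with values in the $n$-th roots of unity. It then defines a central extension $\hat E$ of $\bar E$ of order $n^2$. The twisted group algebra is $kLf$, where $L=P\rtimes\hat E$ and $f$ is a central idempotent. We may assume $L\in\mathcal L$.

The bimodule $Y=kX\otimes_{kX_e}(V\otimes kLf)$ induces a Morita equivalence between $kLf$ and $kX\operatorname{Tr}_{X_e}^X(e)$. Both algebras are symmetric, so $[Y][Y]^\circ=[kX\operatorname{Tr}_{X_e}^X(e)]$. On restriction to the Sylow subgroup $P\times P$, the module $V\otimes kLf$ is a summand of a sum of copies of $kL$. Hence $[Y]\in T^\Delta(X,L)$. Now sum over the $X$-orbits of idempotents $e$. ∎

**Proposition 3.2.** *There are finitely many $x_i,y_i\in M_A$ with $[A]=\sum_ix_iy_i^\circ$.*

*Proof.* The bimodule $A$ has a diagonally embedded defect group as vertex. By Lemma 2.1, $[A]$ is an integral combination of modules $\operatorname{Ind}_X^{G\times G}\lambda$, where $X$ is as in Lemma 3.1 and both projections $p_1,p_2:X\to G$ have $p'$-kernel. We have
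$$\operatorname{Ind}_X^{G\times G}\lambda\cong kG\otimes_{kX}\operatorname{Ind}_{\operatorname{diag}X}^{X\times X}\lambda\otimes_{kX}kG,$$
where $X$ acts on the outer factors through $p_1$ and $p_2$. All three factors are $p$-permutation bimodules with twisted diagonal vertices. Insert the expression for $[kX]$ from Lemma 3.1 after the first factor, and multiply by $[A]$ on both sides. ∎

An *isometry* $\varphi:M_B\to M_A$ is an additive bijection with $\varphi(x)^\circ\varphi(y)=x^\circ y$ for all $x,y$.

**Theorem 3.3.** *The map $\gamma\mapsto(x\mapsto\gamma x)$ is a bijection from the $p$-permutation equivalences in $T^\Delta(A,B)$ to the isometries $M_B\to M_A$.*

*Proof.* An equivalence $\gamma$ clearly gives an isometry. Write $[B]=\sum x_iy_i^\circ$ with $x_i,y_i\in M_B$. Then $\gamma=\sum(\gamma x_i)y_i^\circ$, so the isometry determines $\gamma$.

Conversely, given $\varphi$, put $\gamma=\sum\varphi(x_i)y_i^\circ$. For $w\in M_B$ we have
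$$\varphi(w)^\circ\gamma=\sum w^\circ x_iy_i^\circ=w^\circ.$$
So $\gamma^\circ\varphi(w)=w$, and therefore $\gamma^\circ\gamma=\sum x_iy_i^\circ=[B]$.

It also follows that $\varphi(w)^\circ(\gamma v-\varphi(v))=0$ for all $v,w\in M_B$. Since $\varphi$ is onto, Proposition 3.2 for $A$ gives $\gamma v=\varphi(v)$. Thus $\gamma\gamma^\circ$ fixes $M_A$ pointwise. By Proposition 3.2 again, $\gamma\gamma^\circ=\gamma\gamma^\circ[A]=[A]$. ∎

**Lemma 3.4.** *The $\mathbb Z$-rank of $M_A$ is at most a number $r_0$ depending only on $p,d,s$.*

*Proof.* The $(A,kL)$-bimodules lie in at most $|L|$ blocks of $k[G\times L]$, each of defect at most $2d$. So it suffices to bound, in terms of $S$, the number of indecomposable $p$-permutation modules in a block $k\Gamma c$ with defect group $S$.

Those with vertex $U$ correspond to the simple $kN_\Gamma(U)\operatorname{br}_U(c)$-modules. Each of these lies over a simple $kC_\Gamma(U)e$-module for some $c$-Brauer pair $(U,e)$. After conjugation, $(U,e)$ lies in a fixed maximal Brauer pair. This leaves one $e$ for each $U\le S$.

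The block $e$ has defect groups of order at most $|S|$, so it has at most $|S|^2$ simple modules by the Brauer–Feit theorem [BF]. Over each of them lie at most $|N_\Gamma(U):C_\Gamma(U)|\le|\operatorname{Aut}U|$ simple modules, since this index bounds the length of the induced module. The total is at most $|S|^2\sum_{U\le S}|\operatorname{Aut}U|$. ∎

**Proof of Theorem A.**

*Positivity.* By Lemma 2.2, $\mathbb C\otimes\Lambda$ is a $*$-algebra of operators on the finite-dimensional Hilbert space $\bigoplus_{L,Q,u}V_{Q,u}(L)$. It is therefore $*$-isomorphic to a product $\prod_j\operatorname{Mat}_{n_j}(\mathbb C)$.

Let $\tau:\Lambda\to\mathbb Z$ be the trace of the regular representation. Then $\tau=\sum_jn_j\operatorname{tr}_j$. Hence $\tau(w^\circ)=\tau(w)$ for $w\in\Lambda$, and
$$\tau(w)\ge\|\Theta_w\|\quad\text{whenever $\Theta_w$ is positive semidefinite.}\tag{3}$$
For $x$ in $\Lambda$ or in $M_A$ we have $\Theta_{x^\circ x}=\Theta_x^*\Theta_x$, which is nonzero if $x\ne0$. So $(x,y)=\tau(x^\circ y)$ is a positive definite symmetric integral form on both $\Lambda$ and $M_A$.

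*The discriminant.* Let $N$ be the discriminant of this form on $\Lambda$, and let $\#$ denote dual lattices. Then $N\Lambda^\#\subseteq\Lambda$.

Let $v\in M_A^\#$. For $y\in M_A$ and $w\in\Lambda$ we have $(w,y^\circ v)=(yw,v)\in\mathbb Z$. So $y^\circ v\in\Lambda^\#$. By Proposition 3.2,
$$Nv=\sum_ix_i\,(Ny_i^\circ v)\in M_A.$$
Thus $M_A$ has discriminant at most $N^r$, where $r\le r_0$ is its rank.

*Reduction.* By Hermite's inequality, $M_A$ has a $\mathbb Z$-basis $v_1,\dots,v_r$ with
$$\prod_i(v_i,v_i)\le c:=(4/3)^{r_0(r_0-1)/2}N^{r_0}.$$
Each factor is a positive integer, so $(v_i,v_i)\le c$. By (3), $\|\Theta_{v_i}\|^2\le c$.

Put $g_{ij}=v_i^\circ v_j\in\Lambda$. The element $c\,v_j^\circ v_j-g_{ij}^\circ g_{ij}$ acts as
$$\Theta_{v_j}^*\,(c-\Theta_{v_i}\Theta_{v_i}^*)\,\Theta_{v_j},$$
which is positive semidefinite. Applying $\tau$ gives $(g_{ij},g_{ij})\le c^2$.

So the $g_{ij}$ lie in a finite subset of $\Lambda$ that does not depend on $A$. Two blocks with the same matrix $(g_{ij})$ have isometric lattices, and are equivalent by Theorem 3.3. ∎

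Counting lattice points bounds the number of classes by $r_0(2c+1)^{r_0^2\operatorname{rank}\Lambda}$.

## 4. Hochschild cohomology

Identity (2) holds in characteristic zero, whereas positive-degree Hochschild cohomology is torsion. To transport the identity, we write $HH^*(RG)$ as a quotient of a torsion-free ring.

### 4.1. A torsion-free cover of group cohomology

Let $K$ be an algebraic closure of the fraction field of $\mathcal O$, with a fixed embedding of $\overline{\mathbb Q}$. Put $\mathsf H(G)=H^*(G,R)$. Let $W_Q$ be the monoid algebra over $K$ of the *multiplicative monoid* of $\mathsf H(Q)$. It has a basis of symbols $\langle\theta\rangle$, with $\langle\theta\rangle\langle\eta\rangle=\langle\theta\eta\rangle$.

Let $\Phi(G)$ be the algebra, under pointwise operations, of conjugation-invariant functions $F$ that assign an element $F(\alpha)\in W_Q$ to every injection $\alpha:Q\to G$, for all $Q$.

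Call a homomorphism $f:X\to G$ *admissible* if its kernel has order prime to $p$. For such $f$ we define maps $f^*$ and $f_!$.

* On $\mathsf H$, the map $f^*$ is the usual one, and $f_!=|\ker f|^{-1}\operatorname{cor}_{f(X)}^G\circ\inf^{-1}$. Here inflation $\mathsf H(f(X))\to\mathsf H(X)$ is bijective.
* On $\Phi$,
$$(f^*F)(\delta)=F(f\delta),\qquad (f_!F)(\alpha)=\frac1{|X|}\sum_{v\in G,\ \delta:\ c_vf\delta=\alpha}F(\delta).$$

For inclusions we write $\operatorname{res}$ and $\operatorname{tr}$. In both $\mathsf H$ and $\Phi$, pull-backs are functorial algebra maps, transfers are transitive, and inner automorphisms act trivially. The Frobenius formulas hold, and
$$f^*\operatorname{tr}_S^G=\sum_{v\in f(X)\backslash G/S}\operatorname{tr}_{X_v}^X\,(c_v^{-1}f|_{X_v})^*,\qquad X_v=f^{-1}(vSv^{-1}),\tag{4}$$
$$f_!\operatorname{tr}_P^X=(f|_P)_!\qquad\text{for $p$-subgroups }P\le X.\tag{5}$$
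For $\Phi$, (4) follows by splitting $G/S$ into $X$-orbits, and (5) by substitution. For $\mathsf H$, (4) is standard. Formula (5) follows from (4) and the fact that transfer from $P$ to $P\ker f$ is $|\ker f|$ times inflation.

For $\theta\in\mathsf H(G)$ put
$$\hat\theta=(\alpha\mapsto\langle\alpha^*\theta\rangle,\ \theta)\in\Phi(G)\times\mathsf H(G).$$
Let $\Omega(G)$ be the $\mathcal O$-span of the elements $\operatorname{tr}_S^G\hat\theta$, for $S\le G$ and $\theta\in\mathsf H(S)$.

**Lemma 4.1.** *(a) Each $\Omega(G)$ is a unital algebra, and $\Omega$ is stable under all $f^*$ and $f_!$. If $P$ is a Sylow $p$-subgroup of $G$, then $\rho=\operatorname{tr}_P^G(1)$ is a unit of $\Omega(G)$.*

*(b) The projection $\Omega(G)\to\Phi(G)$ is injective. The projection $\pi:\Omega(G)\to\mathsf H(G)$ is surjective.*

*Proof.* (a) We have $\hat1=1$, $\hat\theta\hat\eta=\widehat{\theta\eta}$ and $f^*\hat\theta=\widehat{f^*\theta}$. So (4) and the Frobenius formulas give closure under pull-backs and products.

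The components of $\rho$ are the integers $|(G/P)^{\alpha Q}|$ and $|G:P|$, all prime to $p$. Thus $\rho$ is a root of an integer polynomial with constant term prime to $p$, and is a unit in $\mathcal O[\rho]$.

Consequently $y=\operatorname{tr}_P^G\operatorname{res}^G_P(\rho^{-1}y)$ for all $y\in\Omega(G)$. So $\Omega(G)$ is spanned by the generators in which $S$ is a $p$-group. An admissible map is injective on $p$-subgroups, so (5) gives closure under $f_!$.

(b) Surjectivity is clear. Restriction to a Sylow subgroup is injective on $\mathsf H$, so for injectivity we may assume that $G$ is a $p$-group.

Suppose that $\sum c_{S,\theta}\operatorname{tr}_S^G\hat\theta$ has first component zero, where the sum is over representatives of the conjugacy classes of pairs $(S,\theta)$. Suppose some $c_{S,\theta}\ne0$, and choose one with $|S|$ maximal. Evaluate at an isomorphism $\alpha:Q\to S$. The coefficient of $\langle\alpha^*\theta\rangle$ is $c_{S,\theta}\,|N_G(S,\theta):S|$. This is nonzero in $K$, a contradiction. ∎

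We now regard $\Omega(G)$ as a subalgebra of $\Phi(G)$. The map $\pi$ commutes with products, pull-backs and push-forwards.

### 4.2. Passing to Hochschild cohomology

We use the Hochschild construction for Green functors; compare [Bo]. For $\mathsf M\in\{\Phi,\Omega,\mathsf H\}$, let $\mathsf M^c(G)$ consist of the conjugation-equivariant families $(y_g)_{g\in G}$ with $y_g\in\mathsf M(C_G(g))$. Define
$$(yy')_g=\sum_{(v,w)}\operatorname{tr}_{C_G(v,w)}^{C_G(g)}(\operatorname{res}y_v\cdot\operatorname{res}y'_w),\tag{6}$$
where the sum is over the $C_G(g)$-orbits of pairs with $vw=g$.

The centraliser decomposition identifies $\mathsf H^c(G)$ with $HH^*(RG)$. Under it, (6) is the cup product, by Siegel and Witherspoon [SW, Theorem 5.1].

For $y\in\Phi^c(G)$ write $y(\alpha,g)=y_g(\alpha)$. Expanding the transfers in (6) gives
$$(yy')(\alpha,g)=\sum_{v,w\in C_G(\alpha Q),\ vw=g}y(\alpha,v)\,y'(\alpha,w).$$
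We therefore have algebra homomorphisms
$$\prod_QW_Q\otimes V_Q(G)=\Phi^c(G)\ \hookleftarrow\ \Omega^c(G)\ \overset{\pi}{\twoheadrightarrow}\ HH^*(RG).$$
We let $\Theta_x$ act on $\Phi^c$ as $1\otimes\Theta_x$. By bilinearity, Lemma 2.3 remains true on $\Phi^c$.

We need two facts about the Batalin–Vilkovisky (BV) operator.

* For any symmetric $R$-algebra and any symmetrising form, the dual of Connes' operator gives an operator $\Delta$ of degree $-1$ on Hochschild cohomology. By [Me] and [Tr], it determines the Gerstenhaber bracket through
$$[\zeta,\eta]=(-1)^{|\zeta|}\big(\Delta(\zeta\eta)-\Delta(\zeta)\eta\big)-\zeta\Delta(\eta).\tag{7}$$
* For the standard form on $RG$, the operator $\Delta$ acts on the component $\mathsf H(C_G(g))$ by an operator $\Delta_g$. Such an operator is defined for every central element $g$ of a group. These operators are additive in $g$, natural for homomorphisms, and commute with transfer from subgroups containing $g$ [BKL, Theorem 1.1].

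**Proposition 4.2.** *For $x\in T^\Delta(G,H)$, the operator $\Theta_x$ maps $\Omega^c(H)$ into $\Omega^c(G)$. There is a unique map $t_x:HH^*(RH)\to HH^*(RG)$ with $t_x\pi=\pi\Theta_x$. It is graded, $R$-linear and commutes with $\Delta$. Moreover $t_{xy}=t_xt_y$, and $t_{[A]}$ is multiplication by $a$.*

*Proof.* For admissible $f:X\to G$ and for $\lambda:X\to k^\times$, define operations on $\mathsf M^c$ by
$$(f^*y)_\xi=(f|_{C_X(\xi)})^*y_{f(\xi)},\qquad(\lambda y)_\xi=\lambda(\xi)y_\xi,\qquad (f_!y)_g=\sum_\xi(c_{v_\xi}f|_{C_X(\xi)})_!\,y_\xi .$$
The last sum is over representatives $\xi$ of the classes of $X$ that map into the class of $g$. The element $v_\xi$ conjugates $f(\xi)$ to $g$, and each term is a push-forward to $C_G(g)$.

By Lemma 4.1 these operations preserve $\Omega^c$ and commute with $\pi$. On $\mathsf H^c$ they are graded and $R$-linear. They commute with $\Delta$ by the second fact above.

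On $\Phi^c$, the definition expands to
$$(f_!y)(\alpha,g)=\frac1{|X|}\sum y(\delta,\xi),\tag{8}$$
summed over $v\in G$ and $(\delta,\xi)\in S_{Q,1}(X)$ with ${}^v(f\delta,f\xi)=(\alpha,g)$.

Let $x=[\operatorname{Ind}_X^{G\times H}\lambda]$, where both projections $p_1,p_2$ of $X$ are admissible. The Brauer quotient of $x$ at $U$ is the monomial module on the $U$-fixed cosets of $X$. Hence
$$\kappa_x(\alpha,g;\beta,h)=\frac1{|X|}\sum\lambda(\xi)^{-1},$$
summed over $(v,v')\in G\times H$ and $(\delta,\xi)\in S_{Q,1}(X)$ with ${}^v(p_1\delta,p_1\xi)=(\alpha,g)$ and ${}^{v'}(p_2\delta,p_2\xi)=(\beta,h)$. In $\Theta_xy$, the sum over $v'$ cancels the factor $|H|^{-1}$. Comparing with (8) gives
$$\Theta_xy=p_{1!}(\lambda^{-1}p_2^*y).\tag{9}$$
So $\Theta_x$ preserves $\Omega^c$, and the same formula on $\mathsf H^c$ defines $t_x$.

By Lemma 2.1, such elements $x$ span $T^\Delta(G,H)$. This gives existence for all $x$. Uniqueness and $t_{xy}=t_xt_y$ follow because $\pi$ is onto.

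For admissible $f:X\to G$, the map $f_!$ is multiplication by $|G|/|X|$ both on $H^0$ and on the $Q=1$ component of $\Phi$. So by (9) and linearity, the $Q=1$ component of $\Theta_x(1)$ lies in $Z(\mathcal OG)$, and its image in $Z(RG)$ is $t_x(1)$. By Lemma 2.3(a), $t_{[A]}(1)=a$. Finally, applying $\pi$ to $\Theta_{[A]}y=\Theta_{[A]}(1)\,y$ shows that $t_{[A]}$ is multiplication by $a$. ∎

**Proof of Theorem B(i).** Let $\gamma\in T^\Delta(A,B)$ be a $p$-permutation equivalence and put $t=t_\gamma$. By Proposition 4.2, $t$ restricts to a graded bijection $HH^*(B_R)\to HH^*(A_R)$ with inverse $t_{\gamma^\circ}$. Put $z=t(1)=t(b)\in Z(A_R)$.

Lift classes $\zeta,\eta$ to $\Omega^c(H)$, apply (2), and then apply $\pi$. This gives
$$t(\zeta\eta)\,z=t(\zeta)\,t(\eta).$$
Choosing $\zeta=\eta$ with $t(\zeta)=a$ shows that $z$ is a unit of $Z(A_R)$. So $\sigma=z^{-1}t$ is an isomorphism of graded algebras $HH^*(B_R)\to HH^*(A_R)$.

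Since $t$ commutes with $\Delta$, we have $\sigma\Delta\sigma^{-1}(\zeta)=z^{-1}\Delta(z\zeta)$. This is the BV operator of $A_R$ for the standard symmetrising form composed with multiplication by $z$. Formula (7) holds for every symmetrising form, so $\sigma$ preserves the bracket. ∎

## 5. Isotypies with abelian defect groups

We recall the definition from [BP2, §15]; see also [Mc]. The defect groups and fusion systems of $A$ and $B$ are identified with a common $D$ and $\mathcal F$. For $S\le D$, let $(S,e_S)$ and $(S,f_S)$ be the subpairs of the chosen maximal Brauer pairs.

An *isotypy* is a family of bijective isometries $I_S$, for **all** $S\le D$, from the virtual characters of $(C_H(S),f_S)$ to those of $(C_G(S),e_S)$. The family must be equivariant for the conjugations realising isomorphisms in $\mathcal F$, and must satisfy
$$d^{u,e_{S\langle u\rangle}}\,I_S=I_{S\langle u\rangle}\,d^{u,f_{S\langle u\rangle}}\qquad(u\in C_D(S)).\tag{10}$$
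Here $d^{u,e}\chi$ takes the value $\chi(uge)$ at a $p'$-element $g$ centralising $u$, and is zero on $p$-singular elements. Extend $I_S$ linearly, and by zero on the other blocks. Then (10) persists, by Brauer's second main theorem.

We also use the theorem of Boltje and Carman [BC, Theorem A]. A conjugation-invariant family of virtual characters $\chi_U$ of the groups $N_\Gamma(U)/U$, indexed by the $p$-subgroups of $\Gamma$, has the form $(\chi_{x,U})_U$ if and only if
$$\chi_U(w)=\chi_{U\langle w_p\rangle}(w_{p'})\qquad(w\in N_\Gamma(U)).\tag{11}$$

Assume that $D$ is abelian. The image of $\Theta_{[B]}$ in $V_Q(H)$ has the basis $\phi_{\iota,\psi}$, where $\iota:Q\to D$ runs over the $\mathcal F$-classes of injections and $\psi\in\operatorname{Irr}(f_{\iota Q})$. Define $J:V_Q(H)\to V_Q(G)$ by
$$J\phi_{\iota,\psi}=\phi_{\iota,I_{\iota Q}\psi},$$
with $\phi_{\iota,-\chi}=-\phi_{\iota,\chi}$, and by zero on the other basis vectors.

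By equivariance, $J$ is independent of the representatives and commutes with $\operatorname{Aut}(Q)$. Its adjoint comes from the inverse isotypy, and $J^*J=\Theta_{[B]}$, $JJ^*=\Theta_{[A]}$. As in Lemma 2.3, $J$ satisfies (2).

**Lemma 5.1.** *For every $p$-group $P$ and $x\in T^\Delta(H,P)$ there is $x'\in T^\Delta(G,P)$ with $J\Theta_x=\Theta_{x'}$ on every $V_Q(P)$.*

*Proof.* We may replace $x$ by $[B]x$, whose constituents have abelian vertices. By Lemma 2.1, this is a combination of modules $\operatorname{Ind}_X^{H\times P}\lambda$ with $p_2(X)$ abelian. Each factors through $p_2(X)$. So we may assume that $P$ is abelian.

A twisted diagonal subgroup $U=(\alpha,\delta)(Q)$ of $G\times P$ then has normaliser $C_G(\alpha Q)\times P$. Define
$$\chi'_U(g^{-1},v^{-1})=\big(J\kappa_x(-\,;\delta,v)\big)(\alpha,g).$$
Put $\chi'_U=0$ for all other $p$-subgroups.

This is a conjugation-invariant family of virtual characters, and its block components vanish outside $A$-Brauer pairs. If $U\le D\times P$ and $S=p_1(U)$, then the $e_S$-component of $\chi'_U(-,v)$ is $I_S\chi_{x,U}(-,v)$.

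We check (11), which is trivial unless $U$ is twisted diagonal. Let $(u,v)$ be a $p$-element of its normaliser. Put $U'=U\langle(u,v)\rangle$, $S=p_1(U)$ and $S'=S\langle u\rangle$. We must show that
$$d^{u,e}\chi'_U(-,v)=d^{1,e}\chi'_{U'}(-,1)$$
for each block $e$ of $C_G(S')$.

Both sides vanish unless $(S',e)$ is an $A$-Brauer pair. After conjugation we may therefore assume $S'\le D$ and $e=e_{S'}$. Using (10), then (11) for $x$, then (10) again, we get
$$d^{u,e}\chi'_U(-,v)=I_{S'}d^{u,f_{S'}}\chi_{x,U}(-,v)=I_{S'}d^{1,f_{S'}}\chi_{x,U'}(-,1)=d^{1,e}\chi'_{U'}(-,1).$$
So (11) holds. As $U$ is central in its normaliser, (11) also shows that $\chi'_U$ is constant on cosets of $U$.

Hence $\chi'_U=\chi_{x',U}$ for some virtual $p$-permutation module $x'$. By (1), $x'\in T^\Delta(G,P)$. By construction, $\Theta_{x'}=J\Theta_x$. ∎

**Proof of Theorem B(ii).** Extend $J$ to $\Phi^c(H)$ as $1\otimes J$. Let $y\in\Omega^c(H)$ be supported on the class of $h$. Let $P$ be a Sylow $p$-subgroup of $C=C_H(h)$, so that $h_p\in Z(P)$. By Lemma 4.1,
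$$y_h=\operatorname{tr}_P^Cw,\qquad w=\operatorname{res}^C_P(\rho^{-1}y_h).$$
Let $y'\in\Omega^c(P)$ be supported at $h_p$ with value $w$. If $\pi y=0$, then $\pi y'=0$.

Embed $X=P\times\langle h_{p'}\rangle$ in $H\times P$ by inclusion and projection. For each linear character $\lambda$ of $X/P$ put $x_\lambda=[\operatorname{Ind}_X^{H\times P}\lambda]$. By orthogonality, $\sum_\lambda\lambda(h)\lambda^{-1}p_2^*y'$ is supported at $h$, with value $|X:P|\,p_2^*w=\operatorname{tr}_P^Xw$. So (9) and Lemma 5.1 give
$$y=\sum_\lambda\lambda(h)\Theta_{x_\lambda}y',\qquad Jy=\sum_\lambda\lambda(h)\Theta_{x'_\lambda}y'.$$

By Proposition 4.2, $J$ therefore maps $\Omega^c(H)$ into $\Omega^c(G)$ and $\ker\pi$ into $\ker\pi$. It induces a map $t:HH^*(RH)\to HH^*(RG)$ with $t\,t_{x_\lambda}=t_{x'_\lambda}$.

As $h$ and $\lambda$ vary, the images of the $t_{x_\lambda}$ span $HH^*(RH)$. Hence $t$ is graded, $R$-linear and commutes with $\Delta$. The same argument applies to $J^*$, so $t$ restricts to a bijection $HH^*(B_R)\to HH^*(A_R)$. Since $J$ satisfies (2), the proof of part (i) now applies to $t$. ∎

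## 6. Proof of Theorem D

(a) Use the notation of §3. Twisting modules by the $q$-th power automorphism of $k$ commutes with tensor products and duals, and maps $M_A$ bijectively onto $M_{A^{(q)}}$.

By Lemma 2.1, $\Lambda$ is spanned by modules induced from linear characters of order dividing $m^2$. So the twist fixes $\Lambda$ pointwise. It is therefore an isometry $M_A\to M_{A^{(q)}}$, and Theorem 3.3 applies.

(b) Choose $n$ with $n\equiv1\pmod{p|G|_p}$ and $n\equiv p\pmod{|G|_{p'}}$. The map $g\mapsto g^n$ is the one underlying Kessar's isotypy [Ke]. Since $C_G(g^n)=C_G(g)$, the rule $(\Psi y)_g=y_{g^n}$ defines compatible bijections of $\Phi^c(G)$, $\Omega^c(G)$ and $HH^*(kG)$.

On each $V_Q(G)$, the map $\Psi$ permutes the primitive idempotents by Galois conjugation of characters. So it is multiplicative on $\Phi^c(G)$, hence on $\Omega^c(G)$ and on $HH^*(kG)$. It commutes with $\Delta$, because $\Delta_{g^n}=n\Delta_g=\Delta_g$. Thus it also preserves the bracket.

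Let $\mathrm{Fr}$ be the semilinear Frobenius automorphism of $HH^*(kG)=k\otimes HH^*(\mathbb F_pG)$. The $n$-th power map on $|G|$-th roots of unity reduces to the Frobenius in $k$. The character formula for $a$ therefore gives $\Psi(a)=\mathrm{Fr}(a)$.

So $\Psi^{-1}\mathrm{Fr}$ restricts to a Frobenius-semilinear automorphism of the Gerstenhaber algebra $HH^*(A)$. By Lang's theorem, applied in each degree, its fixed points are an $\mathbb F_p$-form. ∎
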